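\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\pn}{\mathrm{pn}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}

\title{Gallai's path decomposition conjecture\\ for regular graphs of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture of Gallai (1968) asserts that the edges of any connected $n$-vertex graph can be partitioned into at most $\lceil n/2\rceil$ paths. For regular graphs of odd degree this follows from a theorem of Lov\'asz. For even degree $d>4$ it was known only under further assumptions, such as large girth or dense quasirandomness. We prove the conjecture for all $d$-regular graphs with $d$ at least an absolute constant, with no restriction on $n$. In fact, $\lfloor n/2\rfloor$ paths suffice unless the graph is complete of odd order. For large even $d$, we also show that $(1/2-c)n$ paths suffice unless the graph contains a near-clique with few edges leaving it, and we give an asymptotically sharp bound for $K_k$-free graphs.

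\bigskip
\noindent\textit{Keywords:} Path decomposition, Gallai's Conjecture, regular graph, linear forest.
\end{abstract}

\section{Introduction}

All graphs here are finite and simple. A \emph{path decomposition} of a graph $G$ is a partition of $E(G)$ into paths, and the \emph{path number} $\pn(G)$ is the least number of paths in such a partition. The central problem about this parameter is the following (see~\cite{Lov}).

\begin{conjecture}[Gallai, 1968]\label{conj:gallai}
Every connected graph $G$ on $n$ vertices has $\pn(G)\le\lceil n/2\rceil$.
\end{conjecture}

Most progress on it starts from the next result~\cite{Lov}.

\begin{theorem}[Lov\'asz, 1968]\label{thm:lovasz}
Every graph $G$ on $n$ vertices decomposes into at most $\lfloor n/2\rfloor$ paths and cycles. Consequently $\pn(G)\le n$, and $\pn(G)=n/2$ if all degrees are odd.
\end{theorem}

The \emph{E-subgraph} of $G$ is the subgraph induced by the vertices of even degree. Pyber~\cite{Pyb} proved Conjecture~\ref{conj:gallai} when the E-subgraph is a forest, and Fan~\cite{Fan} did so when its blocks are triangle-free and subcubic. Botler and Sambinelli~\cite{BS} extended Fan's theorem to a class that includes all subcubic E-subgraphs. The conjecture is also known for maximum degree at most $5$~\cite{BP}, for planar graphs~\cite{BBB} and for $K_5$-minor-free graphs~\cite{ZLH}. For random graphs the path number is known exactly in a wide range~\cite{GKO,LY}. Every graph has path number at most $2n/3$~\cite{DK,Yan}, and graphs of linear minimum degree have path number at most $n/2+o(n)$~\cite{GGKO}.

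Regular graphs show the limits of the approach through E-subgraphs. If the degree $d$ is odd, Theorem~\ref{thm:lovasz} settles the problem. If $d$ is even, the E-subgraph is the whole graph. In that case Conjecture~\ref{conj:gallai} was verified for $d\le4$ by Favaron and Kouider~\cite{FK}, for graphs of girth at least $d-2$ with two disjoint perfect matchings by Botler and Jim\'enez~\cite{BJ}, and for dense quasirandom graphs by Glock, K\"uhn and Osthus~\cite{GKO}. Montgomery, M\"uyesser, Pokrovskiy and Sudakov~\cite{MMPS} showed that, for large $d$, all but $o(nd)$ edges can be partitioned into $n/2+o(n)$ paths. The uncovered edges may far outnumber the vertices, so this does not bound the path number. We settle the conjecture for all but finitely many degrees.

\begin{theorem}\label{thm:main}
There is $d_0$ such that every connected $d$-regular graph $G$ on $n$ vertices with $d\ge d_0$ satisfies one of the following: either $\pn(G)\le\lfloor n/2\rfloor$, or $d$ is even, $G=K_{d+1}$ and $\pn(G)=\lceil n/2\rceil$.
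\end{theorem}

Thus these graphs also satisfy the stronger conjecture, studied in~\cite{BP,BS}, that $\lfloor n/2\rfloor$ paths suffice for every connected graph with at most $\lfloor n/2\rfloor(n-1)$ edges.

The main step is to show that, for even $d$, only one kind of structure can push the path number close to $n/2$. Write $\partial S$ for the set of edges with exactly one end in $S$. A nonempty set $K$ of vertices of a $d$-regular graph is \emph{$\beta$-closed} if
\[
|K|\le(1+\beta)d\qquad\text{and}\qquad|\partial K|<\beta d .
\]

\begin{theorem}\label{thm:open}
Let $0<\beta\le1/100$ and let $d$ be even and sufficiently large in terms of $\beta$. If $G$ is a $d$-regular graph on $n$ vertices with no $\beta$-closed set, then $\pn(G)\le(1/2-\beta^2/40000)n$.
\end{theorem}

The same argument gives the following bound.

\begin{theorem}\label{thm:free}
Let $k\ge3$. If $d$ is even and $G$ is a $K_k$-free $d$-regular graph on $n$ vertices, then $\pn(G)\le\big(\frac{k-2}{2k-2}+o(1)\big)n$, where $o(1)\to0$ as $d\to\infty$.
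\end{theorem}

The constant is best possible: a balanced complete $(k-1)$-partite graph of degree $d$ needs at least $d/2=\frac{k-2}{2k-2}\,n$ paths.

To prove Theorem~\ref{thm:open}, we distribute the edges among about $d/2$ linear forests and then join paths within each forest. The construction of the forests from a random partition, and the joining of paths in rounds through reserved vertices, follow~\cite{MMPS}; see also~\cite{FFJ}. Confining the uncovered edges to a small vertex set is an idea from iterative absorption (see, e.g.,~\cite{BKLO}). These methods lead to $n/2+o(n)$ paths, and the issue is to save more than the error term. Away from near-cliques, the saving comes from an edge count. In near-cliques that are not closed, it comes from parity: a forest with an odd number of ends in a near-clique can be left with one end there instead of two. Closed sets may leave no room for any error. We treat them exactly, using a theorem from~\cite{GKO} and an auxiliary regular graph without closed sets.

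Section~\ref{sec:lemmas} collects the technical lemmas. Theorems~\ref{thm:open} and~\ref{thm:free} are proved in Section~\ref{sec:open}, and Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:final} discusses what remains open.

\smallskip
\noindent\textbf{Notation.}
We write $[t]=\{1,\dots,t\}$, and $x=y\pm z$ means $|x-y|\le z$. The number of vertices of odd degree in $H$ is $\odd(H)$. An edge is \emph{inside} a set if both its ends lie in that set. A \emph{linear forest} is a union of vertex-disjoint paths, each with at least one edge, and its \emph{ends} are its vertices of degree $1$. By summing degrees, the number of ends of a linear forest $F$ in a set $S$ has the same parity as $|E(F)\cap\partial S|$. For a vertex $v$ of a $d$-regular graph, we put
\[
\varphi(v)=\frac{|\partial N(v)|}{d^2}=\frac1{d^2}\sum_{w\in N(v)}|N(w)\setminus N(v)| .
\]

\section{Technical Lemmas}\label{sec:lemmas}

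We use the theorems of Hall and K\"onig, and Walecki's decomposition of $K_r$ into $r/2$ Hamilton paths for even $r$. We also use Ore's theorem that in an $N$-vertex graph of minimum degree at least $(N+1)/2$, any two vertices are joined by a Hamilton path. Chernoff's bound is applied in the following form. If $Y$ is a sum of independent random variables with values in $[0,L]$, $\E Y\le\Lambda$ and $0<\theta\le1$, then
\[
\Pr(|Y-\E Y|\ge\theta\Lambda)\le2e^{-\theta^2\Lambda/(3L)}.
\]
The next statement is the Local Lemma together with the standard bound on conditional probabilities (see~\cite[Section~2]{HSS}, with all weights equal to $2d^{-10}$).

\begin{lemma}\label{lem:lll}
Let $d$ be large. Consider finitely many bad events determined by independent random variables. Suppose that each has probability at most $d^{-10}$ and shares variables with at most $d^8$ others. Then with positive probability no bad event occurs. Conditioning on this at most doubles the probability of any event that shares variables with at most $d^8$ bad events.
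\end{lemma}

An $N$-vertex graph is \emph{lower-$(p,\varepsilon)$-regular} if any two disjoint sets $S,T$ of at least $\varepsilon N$ vertices are joined by at least $(p-\varepsilon)|S||T|$ edges. Glock, K\"uhn and Osthus~\cite[Section~5]{GKO} proved that for each $0<p<1$ there are $\varepsilon,\varepsilon'>0$ such that every sufficiently large lower-$(p,\varepsilon)$-regular graph $H$ with $\Delta(H)-\delta(H)\le\varepsilon'N$ decomposes into $\max\{\odd(H)/2,\lceil(\Delta(H)+1)/2\rceil\}$ paths. Taking $p=1/2$ and $\gamma=\min\{\varepsilon/2,\varepsilon'\}$ gives the case we need.

\begin{lemma}[Glock, K\"uhn and Osthus]\label{lem:gko}
There is $\gamma>0$ such that, for all large $N$, every $N$-vertex graph $H$ with $\delta(H)\ge(1-\gamma)N$ has
$\pn(H)\le\max\{\odd(H)/2,\lceil(\Delta(H)+1)/2\rceil\}$.
\end{lemma}

The following lemma locates the near-cliques of a regular graph.

\begin{lemma}\label{lem:spots}
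Let $0<\eta\le10^{-5}$. Every $d$-regular graph has a family of disjoint vertex sets, called \emph{spots}, with the following properties.
\begin{enumerate}[(i)]
\item Every vertex $v$ with $\varphi(v)\le\eta$ lies in a spot.
\item Every spot $K$ has $(1\pm5\eta)d$ vertices. Each vertex of $K$ has at least $0.69d$ neighbors in $K$, and each other vertex has at most $0.71d$.
\end{enumerate}
In particular, two vertices of a spot $K$ have at least $0.3d$ common neighbors in $K$, and every vertex meets at most $0.71d$ edges of $\partial K$.
\end{lemma}

\begin{proof}
For $v$ with $\varphi(v)\le\eta$, let $K(v)=\{u:|N(u)\cap N(v)|\ge0.7d\}$. Each vertex of $N(v)\setminus K(v)$ meets at least $0.3d$ edges of $\partial N(v)$, and each vertex of $K(v)\setminus N(v)$ meets at least $0.7d$. Hence $K(v)$ and $N(v)$ differ in at most $5\eta d$ vertices, so $K(v)$ satisfies~(ii). Let the spots be a maximal family of pairwise disjoint sets of this form.

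If $\varphi(v')\le\eta$, then $K(v')$ meets some spot $K(v)$, and so $|N(v)\cap N(v')|\ge0.4d$. The set $N(v')$ contains at most $\eta d^2/2$ nonadjacent pairs. Every edge from $N(v')\cap N(v)$ to $N(v')\setminus N(v)$ belongs to $\partial N(v)$. Therefore $0.4d\,|N(v')\setminus N(v)|\le1.5\eta d^2$, which gives $v'\in K(v)$.
\end{proof}

\subsection{Lemmas on closed sets}

\begin{lemma}\label{lem:closed}
Let $\beta\le1/100$ and let $K$ be a $\beta$-closed set in a $d$-regular graph. Then each vertex of $K$ has more than $(1-\beta)d$ neighbors in $K$, we have $|K|\ge d+1$, and $K$ is disjoint from every other $\beta$-closed set. If $d$ is even, then $|\partial K|$ is even.
\end{lemma}

\begin{proof}
The first and last statements are immediate. If $|K|\le d$, then every vertex of $K$ meets $\partial K$, so $|\partial K|\ge|K|>(1-\beta)d$, a contradiction. Suppose that a $\beta$-closed set $K'$ meets $K$. The neighbors of a common vertex show that $|K\cap K'|>(1-2\beta)d$, and so $|K\setminus K'|<3\beta d$. A vertex of $K\setminus K'$ would then send more than $(1-4\beta)d$ edges to $K'$, which is impossible. Hence $K\subseteq K'$, and $K=K'$ by symmetry.
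\end{proof}

For a closed set $K$ of $G$, let $K^+$ consist of $G[K]$ and the edges of $\partial K$, where each edge of $\partial K$ is made pendant by giving it a new vertex as its outer end.

\begin{lemma}\label{lem:absorb}
Let $\beta\le\min\{\gamma/3,1/100\}$, let $d$ be even and large, and let $K$ be a $\beta$-closed set in a $d$-regular graph $G$. Then $K^+$ decomposes into at most $d/2+1$ paths, each containing at most one edge of $\partial K$.
\end{lemma}

\begin{proof}
Let $\partial K=\{e_1,\dots,e_k\}$ and let $w_i$ be the end of $e_i$ in $K$. Choose distinct vertices $z_1,\dots,z_k\in K$ with $z_i\ne w_i$. The minimum degree of $G[K]$ remains above $(1-3\beta)d$ after up to $k$ paths are deleted. By Ore's theorem, $G[K]$ therefore has edge-disjoint Hamilton paths $P_1,\dots,P_k$ such that $P_i$ joins $w_i$ and $z_i$.

Remove the $k$ paths $P_i+e_i$ from $K^+$. In the graph $H$ that remains on $K$, the vertices $z_i$ have degree $d-2k+1$ and all others have degree $d-2k$. Thus $\odd(H)=k$ and $\delta(H)\ge(1-3\beta)|K|$. Lemma~\ref{lem:gko} gives $\pn(H)\le d/2-k+1$.
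\end{proof}

\section{Regular graphs without closed sets}\label{sec:open}

We prove Theorems~\ref{thm:open} and~\ref{thm:free} together. Fix $0<\beta\le1/100$ and put $\eta=\beta/1000$. Let $G$ be a $d$-regular graph on $n$ vertices, where $d$ is even and large. The absence of closed sets is assumed only in Claim~\ref{cl:parity} and in the final deduction of Theorem~\ref{thm:open}. Asymptotic notation refers to $d\to\infty$ and is uniform in $G$. Fix the spots given by Lemma~\ref{lem:spots} and let $s$ be their number, so that $ds\le n/(1-5\eta)$.

\subsection{A random partition}

Put $a=1/200$, $J=202$ and
\begin{gather*}
t=\lceil d^{a}\rceil,\qquad h=\lceil d^{3a}\rceil,\qquad q=d^{-15a},\qquad \sigma=d^{-21a},\qquad r=2\lceil d^{1-44a}\rceil,\\
\varepsilon=\frac{1-qt}{t-2qt+q},\qquad \tau=\frac{\varepsilon}{t\,(2+(J+1)h)},\qquad p=h\tau,\qquad \mu=\frac{(1-\varepsilon q)d}{rt}.
\end{gather*}
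Then $\varepsilon=\Theta(d^{-a})$, $p=\Theta(d^{-2a})$, $\tau=\Theta(d^{-5a})$ and $\mu=\Theta(d^{43a})$. We often use
\[
\tau/p^2=O(d^{-a}),\qquad q=O(\tau^3),\qquad \sigma=o(q\tau),\qquad 1/r=o(\sigma).
\]

Make the following random choices, all independently.
\begin{itemize}
\item Place each vertex uniformly in one of $r$ \emph{classes} $V_1,\dots,V_r$.
\item Place each vertex in one of $t(2+(J+1)h)$ \emph{cells}, each with probability $\tau$, or in a set $X$ with the remaining probability $1-\varepsilon$.
\item \emph{Mark} each edge with probability $q$. Also give each edge a uniformly random direction and a uniformly random ordering of $[t]$.
\end{itemize}
Let $U$ be the union of the cells. The cells are grouped in advance so that $U=U_1\cup\dots\cup U_t$, with
\[
U_g=T_g\cup T'_g\cup R_{g,0}\cup\dots\cup R_{g,J}.
\]
Here $T_g$ and $T'_g$ are single cells, and each \emph{reservoir} $R_{g,j}$ consists of $h$ cells.

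An \emph{arc} is a marked edge with at least one end in $U$. Every edge that is neither an arc nor inside $U$ is assigned to one of the graphs $G_1,\dots,G_t$: it goes to $G_g$ for the first $g$ in its ordering such that it has no end in $U_g$. Thus $G_g$ avoids $U_g$.

\begin{claim}\label{cl:random}
With positive probability, the following hold for every vertex $v$.
\begin{enumerate}[{\rm(P1)}]
\item Let $C$ be a cell. Then $|S\cap C|=\tau|S|\pm\sigma\tau d$ whenever $S$ is $N(v)$, or $N(w)\setminus N(v)$ with $w$ within distance $2$ of $v$, or a spot $K$ containing $v$, or $K\cap N(v)\cap N(w)$ for such a spot $K$ and some $w\in K$. Moreover,
\[
\sum_{w\in N(v)\cap C}|N(w)\setminus N(v)|=\tau\varphi(v)d^2\pm\sigma\tau d^2 .
\]
\item The vertex $v$ meets at most $2qd$ marked edges and has at most $2d/r$ neighbors in each class. At least $q\tau d/3$ arcs are directed from $v$ to each cell.
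\item If $v\notin U_g$, then $G_g$ has $(1\pm\sigma)\mu$ edges from $v$ to each class. For each spot $K$, at most $0.8\mu$ of these lie in $\partial K$.
\end{enumerate}
Conditioning on these properties at most doubles the probability of any event determined by the choices made within distance $3$ of one vertex.
\end{claim}

\begin{proof}
For (P3), condition on the choices for $v$. A given edge at $v$ lies in $G_g$ and leads to a given class with probability
\[
\frac1r\Big(\frac{1-\varepsilon}{t}+\frac{\varepsilon(1-q)}{t}\Big)\quad\text{if }v\in X,\qquad
\frac1r\cdot\frac{(1-\varepsilon)(1-q)}{t-1}\quad\text{if }v\in U\setminus U_g .
\]
The value of $\varepsilon$ was chosen so that both equal $\mu/d$. These events are independent for distinct edges at $v$, and at most $0.71d$ edges at $v$ lie in $\partial K$. Since $\sigma^2\mu=\Theta(d^a)$, Chernoff's bound shows that each condition in (P3) fails with probability $e^{-\Omega(d^a)}$. It gives the same bound for each condition in (P1) and (P2).

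There are $d^{O(1)}$ nontrivial conditions at $v$, all determined by the choices within distance $3$ of $v$. Apply Lemma~\ref{lem:lll} with one bad event for each vertex.
\end{proof}

From now on we condition on (P1)--(P3). Summing $|N(v)\cap C|$ over all $v$ shows that every cell $C$ has $(1\pm\sigma)\tau n$ vertices. Hence every reservoir has $(1\pm\sigma)pn$ vertices, and $|U|=o(n)$.

\subsection{The main forests}

Let $m=\lceil(1+\sigma)\mu\rceil$. For each $g$ and each pair of distinct classes $V_b,V_{b'}$, use (P3) and K\"onig's theorem to split the edges of $G_g$ between these classes into $m$ matchings. Label the matchings by a uniformly random bijection with $[m]$, independently for all $g$ and all pairs.

Let $Q_1,\dots,Q_{r/2}$ be Hamilton paths decomposing the complete graph on $[r]$. Each element of $[r]$ is an end of exactly one of them. For $g\in[t]$, $i\in[r/2]$ and $c\in[m]$, let $F_{g,i,c}$ be the union, over all $bb'\in E(Q_i)$, of the matching of $G_g$ between $V_b$ and $V_{b'}$ labeled $c$. This is a linear forest avoiding $U_g$, and we call it a \emph{main forest} of \emph{index} $g$. The number of main forests is $trm/2=(1+o(1))d/2$.

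If a vertex $u$ is adjacent to more than $13\sigma d$ ends of a main forest $F$, we \emph{discard} every path of $F$ that has an end adjacent to $u$. Discarded paths leave $F$ and go directly into the final decomposition. Let $Z$ be their number.

\begin{claim}\label{cl:forests}
For every outcome of the partition satisfying {\rm(P1)--(P3)}, we have $\E Z\le n/d^3$. For every labeling, the ends that remain can all be extended by distinct arcs so that each main forest of index $g$ becomes a linear forest with all its ends in $T_g$.
\end{claim}

\begin{proof}
By (P3), a vertex of $V_b\setminus U_g$ is missed by at most $3\sigma m$ of the $m$ matchings of $G_g$ between $V_b$ and $V_{b'}$. Hence every vertex is an end of at most $t(m+3\sigma rm)\le4\sigma d$ main forests.

Fix $F=F_{g,i,c}$ and a vertex $u$. For $bb'\in E(Q_i)$, let $Y_{bb'}$ count the vertices of $N(u)\cap(V_b\cup V_{b'})$ outside $U_g$ that are missed by the corresponding matching of $F$. These variables are independent, each is at most $4d/r$, and their sum has mean at most $6\sigma d$. The number of ends of $F$ in $N(u)$ is at most $4d/r+\sum Y_{bb'}$. By Chernoff's bound, it exceeds $13\sigma d$ with probability at most $2e^{-\sigma r/2}$. Thus $\E Z\le2nd^2e^{-\sigma r/2}\le n/d^3$.

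Now treat the main forests one at a time, extending each end only by an arc directed away from it. An end of a forest of index $g$ has at least $q\tau d/3-4\sigma d>13\sigma d$ unused arcs directed to $T_g$. Each vertex of $T_g$ is adjacent to at most $13\sigma d$ ends of the forest. By Hall's theorem, the ends can be extended to distinct vertices of $T_g$.
\end{proof}

We carry out these extensions. In addition, to each main forest of index $g$ we may add a matching inside $T'_g$, provided that the matchings added to different forests are edge-disjoint. After this, call $(F,K)$ an \emph{odd pair} if $F$ is a main forest and $K$ is a spot containing an odd number of ends of $F$.

\begin{claim}\label{cl:parity}
If $G$ has no $\beta$-closed set, then the partition, the labeling and the added matchings can be chosen so that $Z=o(n)$ and there are at least $\beta ds/30-o(n)$ odd pairs.
\end{claim}

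\begin{proof}
Every spot $K$ has $|K|\le(1+\beta)d$, and hence $|\partial K|\ge\beta d$. Call $K$ \emph{small} if $|\partial K|\le d^{1+11a}$, and \emph{large} otherwise.

\smallskip
\noindent\textbf{Case 1: at least $s/2$ spots are small.}
Here we add no matchings. Let $K$ be a small spot. Call a vertex \emph{light} if it meets fewer than $rd^{-a}$ edges of $\partial K$. Only $O(d^{56a})$ vertices are not light, and they span $O(d^{112a})=o(d)$ edges. So we can fix, before choosing the partition, a set $B_K\subseteq\partial K$ of $\lambda=\lceil\beta d/2\rceil$ edges, each with a light end.

Say that $e\in B_K$ is \emph{good} if it lies in some $G_g$, it joins two distinct classes, and all edges of $\partial K$ between these two classes share a vertex. Write $e=wy$ with $w$ light. If $e$ is not good, then one of the following occurs; the probabilities are computed before conditioning.
\begin{itemize}
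\item The edge $e$ is marked, or lies inside $U$ or inside a class. This has probability at most $q+\varepsilon^2+1/r$.
\item An edge of $\partial K$ disjoint from $e$ joins the same pair of classes as $e$. This has probability at most $2|\partial K|/r^2=o(1)$.
\item Another edge of $\partial K$ joins $w$ to the class of $y$. This has probability at most $d^{-a}$.
\end{itemize}
By Claim~\ref{cl:random}, $e$ is good with conditional probability $1-o(1)$.

Let $x_{g,i}$ count the good edges of $B_K$ that lie in $G_g$ and whose pair of classes is an edge of $Q_i$. Consider distinct $e,f\in B_K$. Before conditioning, they lie in the same $G_g$ with probability at most $1/(t-1)$. Independently of this, their pairs of classes lie in the same $Q_i$ with probability at most $2/r$, as one sees by revealing last the class of an end of $f$ outside $e$. So the conditional probability that both are counted by the same $x_{g,i}$ is at most $4/((t-1)r)\le5m/d$. Since $\min\{x,m\}\ge x-x(x-1)/m$ for every integer $x\ge0$, we get
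\begin{equation}\label{eq:spread}
\E\sum_{g,i}\min\{x_{g,i},m\}\ge(1-o(1))\lambda-5\lambda^2/d\ge0.9\lambda .
\end{equation}

Now fix the partition and consider the random labeling. Let $bb'\in E(Q_i)$, and suppose that $x\ge1$ good edges of $B_K$ lie in $G_g$ between $V_b$ and $V_{b'}$. The edges of $G_g$ in $\partial K$ between these classes form a star with $k$ edges, where $x\le k\le0.8m$ by (P3). The matching labeled $c$ contains one of them with probability $k/m$, and none otherwise. Note that $|1-2k/m|\le1-0.4x/m$. Different pairs of classes are labeled independently, so before the discarding step
\[
\Big|\E\,(-1)^{|E(F_{g,i,c})\cap\partial K|}\Big|\le e^{-0.4x_{g,i}/m}.
\]
Thus $|E(F_{g,i,c})\cap\partial K|$ is odd with probability at least $0.16\min\{x_{g,i}/m,1\}$. Let $W$ count the pairs $(F,K)$ such that $K$ is small and $|E(F)\cap\partial K|$ is odd before discarding. Summing over $c$, we see that each small $K$ contributes at least $0.16\sum_{g,i}\min\{x_{g,i},m\}$ to $\E W$.

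Let $A$ be the sum, over the small spots $K$, of the number of marked edges in $\partial K$. Each term has conditional mean at most $2qd^{1+11a}=o(d)$. By~\eqref{eq:spread}, we can choose the partition so that
\[
\E W-A\ge\frac s2\big(0.144\lambda-o(d)\big)\ge\frac{\beta ds}{30},
\]
where the expectation is over the labeling. Next choose a labeling with $W-dZ\ge\E(W-dZ)$. Since $W\le ds\le2n$, this gives $Z=O(n/d)$ and $W\ge\E W-o(n)$. Discarding a path changes the parity of at most two pairs. The extensions change the parity of at most $A$ pairs with $K$ small. So at least $W-2Z-A\ge\beta ds/30-o(n)$ odd pairs remain.

\smallskip
\noindent\textbf{Case 2: at least $s/2$ spots are large.}
Let $K$ be large and let $g\in[t]$. Before conditioning, the number of edges of $\partial K$ inside $T'_g$ has mean $\tau^2|\partial K|$ and variance at most $(\tau^2+2d\tau^3)|\partial K|$. Call $(K,g)$ \emph{rich} if this number is at least
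\[
D=\tau^2d^{1+11a}/2=\Theta(d^{1+a}).
\]
By Chebyshev's inequality and Claim~\ref{cl:random}, $(K,g)$ is rich with conditional probability $1-o(1)$. Choose a partition with at least $(1-o(1))ts/2$ rich pairs, and a labeling with $Z\le n/d^3$.

For each main forest $F$ in turn, of index $g$ say, build a matching $M_F$ inside $T'_g$ greedily. As long as possible, pick a spot $K$ with $\partial K\cap M_F=\emptyset$, and add an edge of $\partial K$ inside $T'_g$ that is disjoint from $M_F$ and belongs to no earlier matching. Then $|M_F|\le s$, so at most $ds$ edges are chosen in total. An edge lies in $\partial K$ for at most two spots $K$. Hence, apart from at most $4ds/D=o(s)$ \emph{exceptional} spots, each spot $K$ has at most $D/2$ chosen edges in $\partial K$.

Suppose that $F$ has index $g$, that $(K,g)$ is rich, that $K$ is not exceptional, and that $\partial K\cap M_F=\emptyset$. Then at least $D/2$ edges of $\partial K$ inside $T'_g$ meet $V(M_F)$. By (P1), at most $4\tau ds$ edges inside $T'_g$ meet $V(M_F)$. So each $F$ has at most $16\tau ds/D=o(s)$ such spots $K$. There are $rm/2$ main forests of each index, and therefore at least $(1-o(1))ds/4$ pairs $(F,K)$ have $\partial K\cap M_F\ne\emptyset$.

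Add each edge of $M_F$ to $F$ independently with probability $1/2$. Each of these pairs is then odd with probability $1/2$, so some outcome has at least $(1-o(1))ds/8\ge\beta ds/30$ odd pairs.
\end{proof}

For Theorem~\ref{thm:open} we make the choices given by Claim~\ref{cl:parity}. For Theorem~\ref{thm:free} we take any partition satisfying (P1)--(P3) and any labeling with $Z\le n/d^3$, and we add no matchings.

\subsection{The remaining edges}

An edge is \emph{covered} once it belongs to one of our forests or to a discarded path.

\begin{claim}\label{cl:aux}
After discarding at most $2Z$ single edges, the uncovered edges that meet $X$ can be partitioned into $O(\tau d)$ linear forests. Each of these has its ends in at most two cells and its other vertices in $X$.
\end{claim}

\begin{proof}
Each uncovered edge meeting $X$ is an arc or lies inside a class. By (P2), every vertex meets at most $3qd$ such edges. A vertex of $X$ meets at most $2d/r$ uncovered edges inside $X$, while it has at least $q\tau d/3$ uncovered arcs to $T'_1$. So we can greedily extend every uncovered edge $xx'$ inside $X$ to a path $uxx'u'$ with $u,u'\in T'_1$, keeping these paths edge-disjoint.

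The other uncovered edges at a vertex $x\in X$ all lead to $U$. Their number is even unless $x$ is an end of a discarded path, because $d$ is even and no main forest has an end in $X$. Discard one edge at each of the at most $2Z$ vertices $x$ where this number is odd. Pair the remaining edges at each $x\in X$ into paths $uxu'$.

Each of the short paths just constructed meets at most $12qd$ others. Color them greedily with at most $12qd+1$ colors so that paths of the same color are vertex-disjoint. Then split each color class according to the pair of cells containing the ends. There are fewer than $1/\tau$ cells, so this gives $O(qd/\tau^2)=O(\tau d)$ linear forests.
\end{proof}

Call these forests \emph{auxiliary}, and give each of them an \emph{index} $g$ such that $U_g$ contains neither of its cells. Counting both main and auxiliary forests, we now have $M=(1+o(1))d/2$ edge-disjoint linear forests. All uncovered edges lie inside $U$, and the following hold.
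\begin{enumerate}[(F1)]
\item A forest of index $g$ avoids $R_{g,0},\dots,R_{g,J}$, and its ends lie in at most two cells. By (P1), each vertex is adjacent to at most $3\tau d$ of its ends, and each spot contains at most $3\tau d$ of them.
\item Each vertex is an end of $O(\tau d)$ forests. A vertex in a reservoir can be an end only of auxiliary forests.
\end{enumerate}
For (F2), note that a vertex of $T_g$ is an end of at most $2qd$ main forests, by (P2), and a vertex of $T'_g$ is an end of at most $2\tau d$, by (P1).

\subsection{Joining the paths}

We work in rounds $0,1,\dots,J$. Let $F$ be a forest of index $g$. A \emph{link} for $F$ in round $j$ is a path of two or three uncovered edges that joins ends of two distinct paths of $F$ and has its interior in $R_{g,j}\setminus V(F)$. Adding a link to $F$ merges two paths and creates no new end. In particular, the statements about ends in (F1) and (F2) remain true throughout.

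\begin{claim}\label{cl:available}
At all times, if $v$ is an end of a forest of index $g$, then only $O(\tau d)$ edges from $v$ to $R_{g,0}\cup\dots\cup R_{g,J}$ are covered. Moreover, every covered edge inside $R_{g,j}$ is the middle edge of a link added in round $j$.
\end{claim}

\begin{proof}
A covered edge inside $U$ is an arc directed into some $T_{g'}$, or lies inside some $T'_{g'}$, or belongs to a link. By (F1), the first and last edges of a link do not lie inside a reservoir. This proves the second statement.

For the first, let $vw$ be one of the edges in question. At most $2qd$ of them are arcs. Since $v$ is not in a reservoir of $U_g$, each of the others is the first or last edge of a link for some forest $F'$. Then either $v$ was an end of $F'$, or $w$ was, in which case $F'$ is auxiliary. By (F2) and Claim~\ref{cl:aux}, there are $O(\tau d)$ such forests $F'$, and each has at most two edges at $v$.
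\end{proof}

In round $0$, consider each forest $F$, of index $g$ say, and each spot $K$. As long as two distinct paths of $F$ have ends $v,v'\in K$, add a link $vwv'$ with $w\in K\cap R_{g,0}$. Such a link always exists. Indeed, by Lemma~\ref{lem:spots} and (P1), the vertices $v$ and $v'$ have at least $(0.3-\sigma)pd$ common neighbors in $K\cap R_{g,0}$, while (F1) and Claim~\ref{cl:available} exclude only $O(\tau d)=o(pd)$ of them.

After round $0$, each spot $K$ contains at most two ends of $F$, and exactly one if $(F,K)$ is an odd pair. Call a path \emph{local} if its two ends lie in the same spot. Later rounds only remove ends, so from now on
\begin{equation}\label{eq:local}
\text{the number of local paths in all forests}\ \le\ Ms-(\text{number of odd pairs}).
\end{equation}

In each round $j\ge1$, add links in any order until no forest has one. Let $n_j$ be the total number of paths in all forests after round $j$, and let $\ell_j$ be the number of local ones. Put $\psi=\min_v\varphi(v)$.

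\begin{claim}\label{cl:round}
For $1\le j\le J$,
\[
\max\big\{(1+\psi)n_j,\ (1+\eta)n_j-\eta\ell_j\big\}\le\big(\tfrac12+o(1)\big)n+O(d^{-a})\,n_{j-1}.
\]
\end{claim}

\begin{proof}
Consider the situation at the end of round $j$. Let $P$ be a path of a forest $F$ of index $g$, and put $R=R_{g,j}$. Let $N_P$ be the set of vertices of $R$ adjacent to an end of $P$. Let $A_P\subseteq N_P$ consist of the vertices outside $F$ that are joined to an end of $P$ by an uncovered edge. A \emph{dart} of $R$ is an ordered pair $(w,z)$ of adjacent vertices of $R$. It \emph{touches} a set if $w$ or $z$ lies in that set. We count in two ways the number $I$ of pairs consisting of a path $P$ in one of the forests and a dart of the corresponding reservoir touching $N_P$.

\smallskip
\noindent\textbf{Lower bound.}
Let $v$ be an end of $P$. By (P1), the number of darts touching $N(v)\cap R$ is
\[
\sum_{w\in N(v)\cap R}\Big(|N(w)\cap R|+|(N(w)\setminus N(v))\cap R|\Big)=(1+\varphi(v)+o(1))\,p^2d^2 .
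\]
So every path contributes at least $(1+\psi-o(1))p^2d^2$ to $I$.

We show that a path that is not local contributes at least $(1+\eta-o(1))p^2d^2$. If one of its ends $v$ lies in no spot, this holds because $\varphi(v)>\eta$. Otherwise its ends $v,v'$ lie in different spots, and Lemma~\ref{lem:spots} gives $|N(v')\setminus N(v)|\ge0.38d$. Then $|N_P|\ge(1.38-o(1))pd$ by (P1), and the path contributes at least $(1.38-o(1))p^2d^2$.

Writing $\Phi$ for the maximum in the statement and noting that $\Phi\ge n_j$, we obtain $I\ge(1-o(1))\Phi\,p^2d^2$.

\smallskip
\noindent\textbf{Upper bound.}
A dart touching $N_P$ is of at least one of the following three kinds.

\emph{Its edge is uncovered and it touches $A_P$.} This cannot happen for one dart and two distinct paths of the same forest, since that forest would then have a link. A reservoir has at most $(1+\sigma)^2p^2dn$ darts. So this kind contributes at most $M(1+\sigma)^2p^2dn=(\frac12+o(1))np^2d^2$.

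\emph{Its edge is covered.} At most $n_{j-1}$ links were added in round $j$. By Claim~\ref{cl:available}, there are at most $2n_{j-1}$ such darts in total. By (F1), each touches $N_P$ for at most $6\tau d$ paths $P$ of any one forest. So this kind contributes $O(\tau d^2n_{j-1})$.

\emph{It touches $N_P\setminus A_P$.} A vertex of $R\cap V(F)$ is interior to a link added to $F$ in round $j$, and it lies in $N_P$ for at most $3\tau d$ paths $P$ of $F$. By Claim~\ref{cl:available}, each set $N_P\setminus A_P$ has only $O(\tau d)$ further vertices. Hence $\sum_P|N_P\setminus A_P|=O(\tau d\,n_{j-1})$, the sum being over the paths of all forests. A vertex lies in at most $3pd$ darts, so this kind contributes $O(\tau pd^2n_{j-1})$.

The claim follows on dividing by $p^2d^2$, because $\tau/p^2=O(d^{-a})$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:open} and~\ref{thm:free}]
Since $n_0\le nd$ and $(J-1)a>1$, iterating Claim~\ref{cl:round} gives $n_{J-1}\le n$. One more application gives
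\begin{equation}\label{eq:last}
\max\big\{(1+\psi)n_J,\ (1+\eta)n_J-\eta\ell_J\big\}\le\big(\tfrac12+o(1)\big)n .
\end{equation}
The edges still uncovered lie inside $U$, so they decompose into at most $|U|$ paths by Theorem~\ref{thm:lovasz}. Including the discarded paths and edges, we have
\[
\pn(G)\le n_J+3Z+|U|=n_J+o(n).
\]

If $G$ is $K_k$-free, then by Tur\'an's theorem each $N(v)$ spans at most $(1-\frac1{k-2})\frac{d^2}2$ edges. Hence $\psi\ge\frac1{k-2}$, and \eqref{eq:last} yields Theorem~\ref{thm:free}.

If $G$ has no $\beta$-closed set, then \eqref{eq:local}, Claim~\ref{cl:parity} and $ds\le n/(1-5\eta)$ give
\[
\ell_J\le\Big(\frac12-\frac\beta{30}\Big)ds+o(n)\le\Big(\frac12-\frac{\beta}{35}\Big)n .
\]
By~\eqref{eq:last}, $n_J\le\big(\frac12-\frac{\eta\beta}{35(1+\eta)}+o(1)\big)n$. As $\eta=\beta/1000$, Theorem~\ref{thm:open} follows.
\end{proof}

\section{Gallai's Conjecture for regular graphs}\label{sec:main}

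We now deduce Theorem~\ref{thm:main}. By Lemma~\ref{lem:absorb}, a closed set $K$ can be handled with $d+2$ path ends, while $K$ may have only $d+1$ vertices. We make up this deficit by continuing some paths out of $K$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:lovasz}, we may assume that $d$ is even. Fix $\beta=\min\{\gamma/3,1/100\}$, write \emph{closed} for $\beta$-closed, and let $d$ be large.

If $V(G)$ is closed, then $\pn(G)\le d/2+1$ by Lemma~\ref{lem:absorb}. This is at most $\lfloor n/2\rfloor$ unless $n=d+1$. In that case $G=K_{d+1}$, and counting edges gives $\pn(G)=d/2+1=\lceil n/2\rceil$.

So assume that $V(G)$ is not closed. By Lemma~\ref{lem:closed} and connectivity, the closed sets are disjoint and each closed set $K$ has $|\partial K|\ge2$. Let $O$ be the set of vertices in no closed set. Form a graph $G^\circ$ from $G$ as follows. For every closed set $K$, replace the end in $K$ of each edge of $\partial K$ by a new vertex of degree $1$, called a \emph{leaf of $K$}, and then delete $K$. The vertices of $O$ still have degree $d$.

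A path of $G^\circ$ is \emph{returning} if its ends are leaves of the same closed set. Such a path has at least two edges. For a path decomposition $\D$ of $G^\circ$, let $\theta(\D)$ be the number of ends in $O$ of its paths, counted with multiplicity. Let $\nu_K(\D)$ be the number of leaves of $K$ that lie on non-returning paths. All sums below are over the closed sets $K$.

\begin{claim}\label{cl:glue}
Every path decomposition $\D$ of $G^\circ$ satisfies
\[
2\,\pn(G)\le\theta(\D)+\sum_K\big(d+2-\nu_K(\D)\big).
\]
\end{claim}

\begin{proof}
Splitting off the last edge of a returning path as a separate path increases both $\theta$ and one $\nu_K$ by $2$. So we may assume that no path is returning, and hence $\nu_K=|\partial K|$ for all $K$.

Decompose each $K^+$ as in Lemma~\ref{lem:absorb}. These paths have at most $d+2-|\partial K|$ ends in $K$. Each edge of $\partial K$ is an end edge of one path of $K^+$ and of one path of $\D$, and we glue the two paths along it. A path of $K^+$ takes part in at most one gluing, and a path of $\D$ is extended into each closed set at most once. So the result is a path decomposition of $G$. Counting its ends proves the claim.
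\end{proof}

Call a closed set \emph{simple} if no vertex of $O$ has two neighbors in it. Say that $\D$ is \emph{admissible} if $\nu_K(\D)\ge1$ for every simple $K$ and
\begin{equation}\label{eq:adm}
\theta(\D)-\sum_K\max\{\nu_K(\D)-1,0\}\le|O| .
\end{equation}

\begin{claim}\label{cl:exists}
The graph $G^\circ$ has an admissible path decomposition.
\end{claim}

\begin{proof}
Obtain a graph $B$ from $G[O]$ by adding, for each simple $K$, a vertex $x_K$ adjacent to the neighbors of $K$ in $O$. Then $d_B(x_K)<\beta d$. For $y\in O$, the difference $d-d_B(y)$ is the number of edges from $y$ to closed sets that are not simple.

Take disjoint copies $B_{i,j}$ of $B$, for $i\in\{0,1\}$ and $j\in\mathbb Z_d$. For every vertex $v$ of $B$ and every $j$, join the copy of $v$ in $B_{0,j}$ to its copies in $B_{1,j+1},\dots,B_{1,j+d-d_B(v)}$. The resulting graph $G^*$ is $d$-regular. The new edges lie in no triangle: such a triangle would contain exactly two new edges, so its third edge would join two copies of the same vertex within one $B_{i,j}$.

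Suppose that $G^*$ has a closed set $S$. By Lemma~\ref{lem:closed}, $G^*[S]$ has minimum degree greater than $|S|/2$, so it is connected and each of its edges lies in a triangle. Hence $S$ lies in one copy of $B$. It contains no vertex $x_K$, since these have too few neighbors in their copy. So $S$ corresponds to a subset of $O$ with the same size and the same edges inside it. This subset is closed in $G$, contrary to the definition of $O$.

By Theorem~\ref{thm:open}, $G^*$ has a path decomposition with at most $|V(G^*)|$ ends. Some copy of $B$ contains at most $|V(B)|$ of these ends, and we identify this copy with $B$. The edges of $G^*$ that meet $O$ correspond bijectively to the edges of $G^\circ$ that meet $O$. Here an edge $yx_K$ corresponds to the edge from $y$ to a leaf of $K$, and the new edges at $y$ correspond to its edges to leaves of closed sets that are not simple.

Cut the paths of $G^*$ at all vertices outside $O$, and keep the pieces that meet $O$. Add each edge of $G^\circ$ between two leaves as a path by itself. This gives a path decomposition $\D$ of $G^\circ$ with
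\[
\theta(\D)\le|V(B)|=|O|+|\{K:K\text{ is simple}\}| .
\]
If $K$ is simple, no piece has both ends at $x_K$, so $\nu_K(\D)=|\partial K|\ge2$. Thus $\D$ is admissible.
\end{proof}

Choose an admissible $\D$ with as few closed sets $K$ satisfying $\nu_K(\D)=0$ as possible.

\begin{claim}\label{cl:positive}
Every closed set $K$ has $\nu_K(\D)\ge1$.
\end{claim}

\begin{proof}
Suppose that $\nu_K(\D)=0$. Then $K$ is not simple, so some $y\in O$ has two edges $e_1,e_2$ to leaves of $K$. The vertex $y$ lies on at least $d/2$ paths of $\D$, and fewer than $\beta d$ paths contain a leaf of $K$. Let $Q$ be a path containing $y$ and no leaf of $K$. Split $Q$ at $y$ into two paths $Q_1,Q_2$, one of which may consist of $y$ alone. Remove $e_1$ and $e_2$ from their paths, and replace $Q$ by $Q_1+e_1$ and $Q_2+e_2$.

If $e_1$ and $e_2$ were on the same path, then that path had no other edge. In this case $\theta$ is unchanged and $\nu_K$ becomes $2$. Otherwise they were on two returning paths, each of which now joins $y$ to a leaf of $K$. In this case $\theta$ increases by $2$ and $\nu_K$ becomes $4$. In both cases no other $\nu_{K'}$ decreases, and the left side of~\eqref{eq:adm} does not increase. This contradicts the choice of $\D$.
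\end{proof}

Combining Claims~\ref{cl:glue} and~\ref{cl:positive} with~\eqref{eq:adm} and Lemma~\ref{lem:closed}, we obtain
\[
2\,\pn(G)\le\theta(\D)-\sum_K\big(\nu_K(\D)-1\big)+\sum_K(d+1)\le|O|+\sum_K|K|=n .
\]
Therefore $\pn(G)\le\lfloor n/2\rfloor$.
\end{proof}

\section{Concluding remarks}\label{sec:final}

The constant $1/2$ in Theorem~\ref{thm:main} cannot be lowered, even when $d$ is even and $n$ is much larger than $d$. Join several copies of $K_{d+1}$ minus an edge in a ring to form a connected $d$-regular graph. The edges inside a copy need at least $d/2+1$ paths, and only two edges leave the copy. So every path decomposition has at least $d$ ends in each copy, and $\pn(G)\ge\frac{d}{d+1}\cdot\frac n2$. In particular, the hypothesis on closed sets in Theorem~\ref{thm:open} cannot be dropped.

Conjecture~\ref{conj:gallai} itself remains open. Among regular graphs, Theorem~\ref{thm:main} leaves finitely many even degrees. The constant $d_0$ given by our proof is very large, and we have not computed it. Two next cases seem natural.
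\begin{enumerate}[1.]
\item Regular graphs of even degree less than $d_0$.
\item Eulerian graphs of large minimum degree.
\end{enumerate}
In the second case closed sets are no longer the only source of tightness, since a vertex adjacent to all others already forces at least $(n-1)/2$ paths. A proof along the present lines would need an analogue of Lemma~\ref{lem:absorb} for parts of the graph dominated by a single vertex.

\begin{thebibliography}{99}
\bibitem{BKLO} B.~Barber, D.~K\"uhn, A.~Lo and D.~Osthus, Edge-decompositions of graphs with high minimum degree, \emph{Adv. Math.} 288 (2016), 337--385.
\bibitem{BBB} A.~Blanch\'e, M.~Bonamy and N.~Bonichon, Gallai's path decomposition in planar graphs, arXiv:2110.08870.
\bibitem{BP} M.~Bonamy and T.~J.~Perrett, Gallai's path decomposition conjecture for graphs of small maximum degree, \emph{Discrete Math.} 342 (2019), 1293--1299.
\bibitem{BJ} F.~Botler and A.~Jim\'enez, On path decompositions of $2k$-regular graphs, \emph{Discrete Math.} 340 (2017), 1405--1411.
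\bibitem{BS} F.~Botler and M.~Sambinelli, Towards Gallai's path decomposition conjecture, arXiv:1911.04546.
\bibitem{DK} N.~Dean and M.~Kouider, Gallai's conjecture for disconnected graphs, \emph{Discrete Math.} 213 (2000), 43--54.
\bibitem{Fan} G.~Fan, Path decompositions and Gallai's conjecture, \emph{J. Combin. Theory Ser. B} 93 (2005), 117--125.
\bibitem{FK} O.~Favaron and M.~Kouider, Path partitions and cycle partitions of Eulerian graphs of maximum degree 4, \emph{Studia Sci. Math. Hungar.} 23 (1988), 237--244.
\bibitem{FFJ} A.~Ferber, J.~Fox and V.~Jain, Towards the linear arboricity conjecture, \emph{J. Combin. Theory Ser. B} 142 (2020), 56--79.
\bibitem{GGKO} A.~Gir\~ao, B.~Granet, D.~K\"uhn and D.~Osthus, Path and cycle decompositions of dense graphs, arXiv:1911.05501.
\bibitem{GKO} S.~Glock, D.~K\"uhn and D.~Osthus, Optimal path and cycle decompositions of dense quasirandom graphs, \emph{J. Combin. Theory Ser. B} 118 (2016), 88--108; arXiv:1503.00494.
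\bibitem{HSS} B.~Haeupler, B.~Saha and A.~Srinivasan, New constructive aspects of the Lov\'asz Local Lemma, \emph{J. ACM} 58 (2011); arXiv:1001.1231.
\bibitem{LY} J.~Lin and H.~Yang, Optimal path decompositions of sparse random graphs, arXiv:2610.37173.
\bibitem{Lov} L.~Lov\'asz, On covering of graphs, in \emph{Theory of Graphs} (P.~Erd\H{o}s and G.~Katona, eds.), Akad\'emiai Kiad\'o, Budapest, 1968, 231--236.
\bibitem{MMPS} R.~Montgomery, A.~M\"uyesser, A.~Pokrovskiy and B.~Sudakov, Approximate path decompositions of regular graphs, arXiv:2406.02514.
\bibitem{Pyb} L.~Pyber, Covering the edges of a connected graph by paths, \emph{J. Combin. Theory Ser. B} 66 (1996), 152--159.
\bibitem{Yan} L.~Yan, \emph{On path decompositions of graphs}, Ph.D. thesis, Arizona State University, 1998.
\bibitem{ZLH} J.~Zhang, Q.~Liu and Y.~Hong, Gallai's path decomposition conjecture for $K_5$-minor-free graphs, arXiv:2611.21673.
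\end{thebibliography}

\end{document}
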